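\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}

\title{Extremal contractions of regular threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{thm}

\newcommand{\MO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\Ker}{Ker}
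\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\begin{abstract}
We classify the $K$-negative birational extremal contractions of regular excellent threefolds, with no assumption on the characteristic or on the residue fields. Exactly one type has to be added to Mori's list. It occurs in residue characteristic two, and its target is not Cohen--Macaulay. We also prove that extremal contractions onto surfaces are conic bundles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The explicit birational geometry of threefolds rests on the classification of extremal contractions of smooth threefolds. This is due to Mori \cite{Mor82} in characteristic zero and to Koll\'ar \cite{Kol91} over any algebraically closed field. For residue characteristics $p>5$, the minimal model program has since been established for threefolds over imperfect fields \cite{DW22}, \cite{Wal23} and in mixed characteristic \cite{BMP}. To our knowledge, the classification has remained open in both settings. In this paper we obtain it for all regular excellent threefolds, including those with residue characteristic $2$, $3$ or $5$. For the terminology, see Subsection \ref{ss-notation}.

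\begin{thm}[Theorem \ref{t-main}]\label{intro-main}
Let $f:X\to Y$ be an extremal Mori contraction of a regular scheme $X$ of dimension three.
\begin{enumerate}
\item If $\dim Y=2$, then $Y$ is regular and $f$ is a conic bundle.
\item If $\dim Y=3$, then $E:=\Ex(f)$ is a prime divisor and $f$ is the blowup along the reduced subscheme $f(E)$. Moreover, either
\begin{enumerate}
\item[(E1)] $Y$ is regular and $f(E)$ is regular of codimension two,
\end{enumerate}
or $f(E)$ is a closed point whose local ring $(A,\m,\kappa)$ has dimension three. In the latter case,
\[
\gr_{\m}A\simeq\bigoplus_{j\geq0}H^0(E,\MO_E(-jE))
\]
and one row of the following table applies.
\end{enumerate}
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c|c}
\text{\rm type}&E&\MO_E(-E)&\mult A&\dim_\kappa\m/\m^2\\ \hline
\text{\rm (E2)}&\P^2_\kappa&\MO(1)&1&3\\
\text{\rm (E3), (E4)}&\text{\rm a normal quadric in }\P^3_\kappa&\MO(1)&2&4\\
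\text{\rm (E5)}&\P^2_\kappa&\MO(2)&4&6\\
\text{\rm (E6)}&\Sigma_{K/\kappa}&\MO(1)&4&7
\end{array}
\]
In case {\rm (E6)}, $K_Y$ is Cartier and $A$ is not Cohen--Macaulay.
\end{thm}

The types (E1)--(E5) are those of Mori, with (E3) and (E4) corresponding to smooth and non-smooth quadrics. In type (E6), the field $\kappa$ has characteristic two, $K=\kappa(\alpha_0,\alpha_1,\alpha_2)$ is an extension of degree $8$ with $\alpha_i^2\in\kappa$, and
\[
\Sigma_{K/\kappa}:=\Proj\,\Ker\Bigl(\sum_{i=0}^2y_i\frac{\partial}{\partial\alpha_i}:K[y_0,y_1,y_2]\to K[y_0,y_1,y_2]\Bigr).
\]
We determine exactly when this additional type appears.

\begin{thm}[Theorem \ref{t-exist}]\label{intro-exist}
A field $\kappa$ is the residue field of a contraction of type {\rm (E6)} if and only if $\kappa$ has characteristic two and $[\kappa:\kappa^2]\geq8$. For such a field, every $\Sigma_{K/\kappa}$ occurs, both in equal characteristic and in mixed characteristic.
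\end{thm}

Thus Mori's list needs no change for regular threefolds of finite type over $\Z$, or over a field of characteristic different from two. By localisation, Theorem \ref{intro-main} also describes birational extremal contractions in any dimension over the points of codimension at most three. For smooth varieties over a perfect field, type (E6) first appears in dimension six (Corollary \ref{c-smooth}). We do not treat the case $\dim Y\leq1$, where already the regular del Pezzo surfaces form an unbounded family \cite[Theorem 1.2]{Tan26}.

Theorem \ref{intro-main} is deduced from two results. The first one extends a theorem of Ando \cite{And85} from complex manifolds to regular schemes of any dimension.

\begin{thm}[Theorem \ref{t-blowup}, Theorem \ref{t-conic}]\label{intro-ando}
Let $f:X\to Y$ be a Mori contraction of a regular scheme $X$, all of whose fibres have dimension at most one.
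\begin{enumerate}
\item If $f$ is birational, then $Y$ is regular and $f$ is the blowup along a (possibly empty) regular closed subscheme of pure codimension two.
\item If $f$ is extremal and not birational, then $Y$ is regular and $f$ is a conic bundle.
\end{enumerate}
\end{thm}

The second one is a theorem of Kobayashi--Ochiai type for surfaces.

\begin{thm}[Theorem \ref{t-surface}]\label{intro-surface}
Let $E$ be a normal projective surface over a field $k=H^0(E,\MO_E)$. Assume that $\omega_E^{-1}$ is a tensor product of two ample invertible sheaves. Then $E$ is isomorphic to $\P^2_k$, to a quadric in $\P^3_k$, or to some $\Sigma_{K/k}$.
\end{thm}

The closest earlier result to Theorem \ref{intro-surface} is due to Tanaka \cite[Theorem 1.3]{Tan26}. He proves that a normal $\Q$-factorial del Pezzo surface of index at least two is $\P^2$, a quadric, or a surface of characteristic two with $K^2=16$. The existence of a regular surface of the last kind is also shown in \cite{Tan26}, and the method of constructing del Pezzo surfaces as quotients of a plane by a derivation of the above form is used there. We need the statement without $\Q$-factoriality, and we need the section ring in the last case, so we give a complete proof.

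\subsection{Overview of the proofs}

Let $F$ be a fibre of a birational extremal Mori contraction $f:X\to Y$. We do not use deformations of curves or a resolution of singularities of $Y$.

If $\dim F=1$, then $R^1f_*$ is the top direct image. Kodaira vanishing in this degree survives in every characteristic (Proposition \ref{p-van}). It forces $-K_X$ to have degree one on the scheme-theoretic fibre, and the description of $f$ follows.

If $\dim F=2$, then $E:=F_{\red}$ is a prime divisor, and
\[
\omega_E^{-1}\simeq\MO_E(-K_X)\otimes\MO_E(-E)
\]
is a product of two ample invertible sheaves $L$ and $M$. The argument has three parts.
\begin{enumerate}
\item[(I)] $E$ is normal.
\item[(II)] $E$ is one of the surfaces in Theorem \ref{intro-surface}.
\item[(III)] The tangent cone of $Y$ is the cone over $(E,M)$.
\end{enumerate}

(I) Otherwise the normalisation of $E$ is a plane over some field, and the conductor is a line $\ell$ which doubly covers a regular curve $\Gamma\subset E$. The conormal bundle of $\Gamma$ in $X$ is then the direct image of $\MO_\ell(-1)$. By adjunction, $\MO_\ell(1)$ would be divisible by two.

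(II) If $E$ is not geometrically normal, we apply the same description of non-normal surfaces to the first non-normal base change of $E$. This gives an inseparable double cover by a plane. Either $H^1(E,L^{-1})=0$ and $E$ is a quadric, or the cover descends to $E$ and is defined by a derivation $D$ with $D^2=0$. The relation $D^2=0$ determines $D$ up to a choice of coordinates.

(III) Kodaira vanishing fails on $\Sigma_{K/\kappa}$, but $H^1(E,M^j)=0$ holds for $j\geq0$ in every case. This is enough to lift sections from $E$ to $X$.

\section{Preliminaries}

\subsection{Notation}\label{ss-notation}

\begin{enumerate}
\item A {\em curve} (resp.\ a {\em surface}) over a field is an integral projective scheme of dimension one (resp.\ two). For an invertible sheaf $L$ on a one-dimensional projective scheme $C$, we set $\deg L:=\chi(L)-\chi(\MO_C)$. We write $L^j$ for $L^{\otimes j}$.
\item A {\em Mori contraction} is a projective morphism $f:X\to Y$ of integral noetherian schemes such that $f_*\MO_X=\MO_Y$, $Y$ is excellent and has a dualising complex, $X$ is regular, and $-K_X$ is $f$-ample. In particular, $Y$ is normal.
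\item A Mori contraction $f$ is {\em extremal} if $\rho(X/Y)=1$. This means that $f$ is not an isomorphism and that, for every Cartier divisor $G$ on $X$, there is $c\in\Q$ such that $G\cdot C=cK_X\cdot C$ for all the curves $C$ in the fibres of $f$. Hence $G$ is $f$-ample, $f$-numerically trivial, or the negative of an $f$-ample divisor.
\item A {\em conic bundle} is a flat projective morphism whose fibres are plane conics.
\item For a birational morphism $f$, $\Ex(f)$ denotes its exceptional locus with the reduced structure.
\end{enumerate}

Let $f$ be an extremal Mori contraction and let $y\in Y$. Divisors on $X\times_Y\Spec\MO_{Y,y}$ extend to $X$. Hence the base change of $f$ to $\Spec\MO_{Y,y}$ is extremal or an isomorphism. We shall mostly work in the following local situation.

\begin{nota}\label{n-local}
Let $f:X\to Y=\Spec A$ be a Mori contraction, where $(A,\m,\kappa)$ is a local ring. Set $F:=X\times_A\kappa$ and $n:=\dim X$. If $r$ is the dimension of the generic fibre, then the dimension formula reads
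\begin{equation}\label{e-dim}
\dim\MO_{X,x}=\dim\MO_{Y,f(x)}+r-\operatorname{tr.deg}_{\kappa(f(x))}\kappa(x).
\end{equation}
In particular, $n=\dim A+r$, and every closed point of $X$ has codimension $n$.
\end{nota}

\subsection{Known results}

\begin{thm}[{\cite[Theorem 12.1]{Lip69}}]\label{t-Lipman}
Let $Z$ be a proper scheme over a noetherian local ring, with fibres of dimension at most one and $H^1(Z,\MO_Z)=0$. Let $N$ be an invertible sheaf on $Z$. If $N$ is relatively numerically trivial (resp.\ nef, resp.\ ample), then $N$ is trivial (resp.\ globally generated, resp.\ relatively very ample).
\end{thm}

\begin{thm}[{\cite[Theorem 4.2]{Tan18}}]\label{t-bc}
Let $P$ be a normal projective variety over a field $k=H^0(P,\MO_P)$. Let $S$ be the normalisation of $(P\times_k\overline k)_{\red}$, with induced morphism $g:S\to P$. Then
\[
K_S+C\sim g^*K_P
\]
for an effective Weil divisor $C$, which can be chosen nonzero if $P$ is not geometrically normal.
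\end{thm}

\begin{thm}\label{t-Bhatt}
Let $(A,\m,\kappa)$ be an excellent local domain with a dualising complex. Let $X$ be a regular integral scheme, projective and surjective over $A$, with closed fibre $F$. Let $N$ be an invertible sheaf on $X$ which is semi-ample and big over $A$.
\begin{enumerate}
\item If $\operatorname{char}\kappa=0$, then $H^i(X,\omega_X\otimes N)=0$ for $i>0$.
\item If $\operatorname{char}\kappa>0$, then $\varinjlim_gH^i_{g^{-1}(F)}(X',g^*N^{-1})=0$ for $i<\dim X$. Here $g:X'\to X$ runs over the normalisations of $X$ in the finite subextensions of a fixed algebraic closure of its function field.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), see \cite[Theorem A]{Mur25}. The assertion (2) is Bhatt's vanishing theorem \cite{Bha20} in the form of \cite[Proposition 3.6]{BMP}.
\end{proof}

\subsection{Tangent cones}

The following standard lemma will identify the singularities of $Y$.

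\begin{lem}\label{l-gr}
We use Notation \ref{n-local}. Let $I\subset\MO_X$ be a coherent ideal sheaf with $\sqrt I=\sqrt{\m\MO_X}$, and set $G_j:=H^0(X,I^j/I^{j+1})$. Assume that
\begin{enumerate}
\item[(a)] $H^1(X,I^j)=0$ for every $j\geq1$, and
\item[(b)] $G_0$ is a field and $\bigoplus_jG_j$ is generated by $G_1$ over $G_0$.
\end{enumerate}
Then $G_0=\kappa$, $H^0(X,I^j)=\m^j$ for every $j$, and $\gr_\m A\simeq\bigoplus_jG_j$.
\end{lem}

\begin{proof}
Set $J_j:=H^0(X,I^j)\subset A$. By (a), we have $J_j/J_{j+1}=G_j$. Then (b) gives $J_1=\m$ and $J_j=\m^j+J_{j+1}$. Hence $J_j=\m^j+J_l$ for every $l>j$. The ideals $H^0(X,\m^l\MO_X)$ define the $\m$-adic topology on $A$, by the theorem on formal functions \cite[4.1.7]{EGA}. Since $\m\MO_X$ contains a power of $I$, we get $J_l\subset\m^j$ for $l\gg0$. Therefore $J_j=\m^j$.
\end{proof}

\section{Contractions with one-dimensional fibres}

In this section, the dimension of $X$ is arbitrary.

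\subsection{Vanishing theorems}

Over a field of positive characteristic, the next proposition is proved in \cite[Subsection 6.3]{Tan25} from the surjectivity of the Frobenius trace and the right exactness of the top direct image. We use the same argument, with arbitrary finite covers in place of the Frobenius morphism.

\begin{prop}\label{p-van}
We use Notation \ref{n-local}. Assume $\dim F=1$. Then the following hold.
\begin{enumerate}
\item $H^1(X,\MO_X)=0$. If $f$ is birational, then also $H^1(X,\omega_X)=0$.
\item $H^1(X,\mathcal G)=0$ for every globally generated coherent sheaf $\mathcal G$.
\item $H^0(F,\MO_F)=\kappa$ and $H^1(F,\MO_F)=0$.
\item Set $e:=\deg(\omega_X^{-1}|_F)$. Then there is a closed immersion $X\hookrightarrow\P^e_A$ such that $\MO(1)|_X\simeq\omega_X^{-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\dim F=1$, the functor $H^1(X,-)$ is right exact on coherent sheaves.

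Let us show (1). It is enough to prove $H^1(X,\omega_X\otimes N)=0$ whenever $N$ is semi-ample and big over $A$, as we can then take $N=\omega_X^{-1}$, and also $N=\MO_X$ if $f$ is birational. By Theorem \ref{t-Bhatt}(1), we may assume $\operatorname{char}\kappa>0$.

Let $g:X'\to X$ be as in Theorem \ref{t-Bhatt}(2). As $X$ is regular, $\MO_X\to g_*\MO_{X'}$ splits locally by the direct summand theorem \cite{Hoc73}, \cite{And18}. Hence the trace $g_*\omega_{X'}\to\omega_X$ is surjective. For the normalised dualising complex $\omega^\bullet_{X'}$, the composition
\[
H^1(X',\omega_{X'}\otimes g^*N)\to H^{1-n}(X',\omega^\bullet_{X'}\otimes g^*N)\to H^1(X,\omega_X\otimes N)
\]
is therefore surjective, and so is its second map. By Grothendieck duality and local duality, the Matlis dual of the second map is
\[
H^{n-1}_F(X,N^{-1})\to H^{n-1}_{g^{-1}(F)}(X',g^*N^{-1}),
\]
which is thus injective. Taking the colimit over $g$, we get $H^{n-1}_F(X,N^{-1})=0$ by Theorem \ref{t-Bhatt}(2). Hence $H^1(X,\omega_X\otimes N)=0$. Thus (1) holds.

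The assertion (2) follows from (1) and the right exactness. Applying (2) to $\MO_F$ and $\m\MO_X$, we see that $H^1(F,\MO_F)=0$ and that $A\to H^0(F,\MO_F)$ is surjective. Thus (3) holds.

Let us show (4). By Theorem \ref{t-Lipman}, $L:=\omega_X^{-1}$ is globally generated and very ample over $A$. By (2) and (3), we have $h^0(F,L|_F)=e+1$. A basis of $H^0(F,L|_F)$ lifts to $H^0(X,L)$, because $H^1(X,\m L)=0$ by (2). The lifts generate $L$ and define a proper morphism $X\to\P^e_A$. It is a closed immersion on the closed fibre, and hence a closed immersion.
\end{proof}

\subsection{Blowups}

\begin{thm}\label{t-blowup}
Let $f:X\to Y$ be a birational Mori contraction whose fibres have dimension at most one. Then $Y$ is regular, and $f$ is the blowup along a (possibly empty) regular closed subscheme of pure codimension two.
\end{thm}

\begin{proof}
The centre has to be $f(\Ex(f))$ with its reduced structure, so the assertion can be checked over each local ring of $Y$. We use Notation \ref{n-local}. If $\dim F=0$, then $f$ is an isomorphism. Assume $\dim F=1$.

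By Proposition \ref{p-van}(1), we have $H^1(F,\omega_X|_F)=0$. Hence
\[
0\leq\chi(F,\omega_X|_F)=1-e,
\]
which gives $e=1$. By Proposition \ref{p-van}(4), we obtain $X\subset\P^1_A$ and $F=\P^1_\kappa$.

Let us show that $A$ is regular. Set $I:=\m\MO_X$. Since $F$ and $X$ are regular, $I/I^2$ is locally free of rank $n-1$ on $F$. It is globally generated, and its degree is
\[
\deg(\omega_X|_F)-\deg\omega_F=1
\]
by adjunction. Thus $I/I^2\simeq\MO^{\oplus(n-2)}\oplus\MO(1)$. It follows that
\[
\bigoplus_{j\geq0}H^0(X,I^j/I^{j+1})=\bigoplus_{j\geq0}H^0(F,\operatorname{Sym}^j(I/I^2))
\]
is generated by its part of degree one, which has dimension $n$. We have $H^1(X,I^j)=0$ by Proposition \ref{p-van}(2). Lemma \ref{l-gr} now gives $\dim_\kappa\m/\m^2=n=\dim A$. Hence $A$ is regular.

Consequently, $X$ is a prime Cartier divisor on $\P^1_A=\Proj A[s_0,s_1]$. It has degree one on the generic fibre and contains the closed fibre. Therefore
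\[
X=\{us_1-vs_0=0\}\qquad\text{for some }u,v\in\m.
\]
If $u$ and $v$ were linearly dependent in $\m/\m^2$, then we could arrange $v\in\m^2$ by a linear change of $s_0,s_1$. Then $X$ would not be regular at $[1:0]\in F$. Hence $u,v$ is part of a regular system of parameters, and $X$ is the blowup along $(u,v)$.
\end{proof}

\subsection{Conic bundles}

\begin{thm}\label{t-conic}
Let $f:X\to Y$ be an extremal Mori contraction all of whose fibres have dimension one. Then $Y$ is regular and $f$ is a conic bundle.
\end{thm}

\begin{proof}
We use Notation \ref{n-local}.

We first show that $A$ is factorial. Let $U\subset Y$ be the regular locus. By (\ref{e-dim}), the complement of $f^{-1}(U)$ has codimension at least two in $X$. Take an invertible sheaf $N_U$ on $U$. Its pullback extends to an invertible sheaf $N$ on $X$, which has degree zero on the generic fibre. As $f$ is extremal, $N$ is $f$-numerically trivial. By Proposition \ref{p-van}(1) and Theorem \ref{t-Lipman}, $N$ is trivial. Hence $N_U\simeq(f_*N)|_U$ is trivial. Thus $\operatorname{Cl}(A)=\Pic U=0$.

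Since $Rf_*\MO_X=\MO_Y$, Grothendieck duality gives $H^1(X,\omega_X)\simeq\omega_A$. This module is reflexive of rank one, and hence free. By the right exactness of $H^1(X,-)$, we obtain
\[
H^1(F,\omega_X|_F)\simeq\omega_A\otimes_A\kappa\simeq\kappa.
\]
Take $s\in H^0(F,\omega_X|_F)$. For every $t\in H^0(F,\omega_X^{-1}|_F)$, the element $st\in H^0(F,\MO_F)=\kappa$ is zero, because $\omega_X|_F$ is not trivial. As $\omega_X^{-1}|_F$ is globally generated, we get $s=0$. Therefore
\[
1-e=\chi(F,\omega_X|_F)=-1,
\]
that is, $e=2$.

By Proposition \ref{p-van}, $F$ is a closed subscheme of $\P^2_\kappa$ with Hilbert polynomial $2j+1$, so it is a conic. The same holds for the generic fibre. For $j\gg0$, the $A$-module $H^0(X,\omega_X^{-j})$ therefore has rank $2j+1$ and is generated by $2j+1$ elements. Hence it is free, and $f$ is flat. Since $X$ is regular, so is $A$.
\end{proof}

\section{Gorenstein surfaces of index at least two}

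\subsection{The surfaces $\Sigma_{K/k}$}

\begin{dfn}\label{d-Sigma}
Let $k$ be a field of characteristic two. Let $K=k(\alpha_0,\alpha_1,\alpha_2)$ be an extension of degree $8$ such that $a_i:=\alpha_i^2\in k$. Set
\[
S:=K[y_0,y_1,y_2],\qquad D:=\sum_{i=0}^2y_i\frac{\partial}{\partial\alpha_i},\qquad R:=\Ker(D:S\to S),
\]
where $\deg y_i=1$ and $D(y_i)=0$. We define $\Sigma_{K/k}:=\Proj R$. The inclusion $k[y_0,y_1,y_2]\subset R$ gives a finite morphism $h:\Sigma_{K/k}\to\P^2_k$, and we set $\MO(1):=h^*\MO_{\P^2}(1)$. We also set
\[
u_{ij}:=D(\alpha_i\alpha_j)=y_i\alpha_j+y_j\alpha_i\in R_1\qquad(i\neq j).
\]
\end{dfn}

\begin{prop}\label{p-Sigma}
For $\Sigma:=\Sigma_{K/k}$, the following hold.
\begin{enumerate}
\item $R=\bigoplus_{j\geq0}H^0(\Sigma,\MO(j))$ and $R_0=k$. The $k$-algebra $R$ is generated by $R_1$, $\dim_kR_1=7$, and $\MO(1)^2=4$.
\item $H^1(\Sigma,\MO(-1))\simeq k$, and $H^1(\Sigma,\MO(j))=0$ for $j\neq-1$.
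\item $\Sigma$ is regular. For $s_i:=y_i/y_0$ and $v_i:=u_{0i}/y_0$, its open subset $\{y_0\neq0\}$ is the spectrum of
\[
k[s_1,s_2,v_1,v_2]/(v_1^2-a_1-a_0s_1^2,\ v_2^2-a_2-a_0s_2^2).
\]
The other two charts are obtained by permuting the indices.
\item $\omega_\Sigma\simeq\MO(-2)$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $B:=k[y_0,y_1,y_2]$. The square-free monomials in the $\alpha_i$ form a $B$-basis of $S$. This basis identifies $(S,D)$ with the Koszul complex of $y_0,y_1,y_2$ over $B$. Hence $R=B\oplus Z_1\oplus Z_2$, where $Z_i$ is the module of $i$-cycles. The module $Z_1=\Ker(B^{\oplus3}\to B(1))$ is generated by $u_{01},u_{02},u_{12}$, and $Z_2$ is freely generated by $D(\alpha_0\alpha_1\alpha_2)$. By the Euler sequence, we obtain
\begin{equation}\label{e-push}
h_*\MO_\Sigma\simeq\MO_{\P^2}\oplus\Omega^1_{\P^2}(1)\oplus\MO_{\P^2}(-1),
\end{equation}
and $R$ is the module of twisted global sections of this sheaf. This proves (1) and (2).

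Let us show (3). We have $v_i=\alpha_i+s_i\alpha_0$. The square-free monomials in $\alpha_0,v_1,v_2$ form a basis of $K[s_1,s_2]$ over $k[s_1,s_2]$. The derivation $D/y_0$ kills $v_1$ and $v_2$, and sends $\alpha_0$ to $1$. Hence its kernel is the stated ring, and the regular ring $K[s_1,s_2]$ is free over it with basis $1,\alpha_0$. Thus (3) holds by flat descent of regularity.

Let us show (4). By duality for $h$ and (\ref{e-push}), we get
\[
h_*(\omega_\Sigma(2))\simeq(h_*\MO_\Sigma)^\vee(-1)\simeq h_*\MO_\Sigma,
\]
where we used $T_{\P^2}\simeq\Omega^1_{\P^2}(3)$. Thus there is an injection $\MO_\Sigma\to\omega_\Sigma(2)$ between sheaves with the same Hilbert polynomial. It is an isomorphism.
\end{proof}

\subsection{Non-normal surfaces}

We begin with a classical computation.

\begin{lem}\label{l-closed}
Let $S$ be a normal surface over an algebraically closed field. Assume that $K_S+C\sim-(L+M)$, where $C$ is an effective Weil divisor and $L,M$ are ample Cartier divisors. Then either
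\begin{enumerate}
\item $S\simeq\P^2$, or
\item $C=0$, $S$ is a quadric in $\P^3$, and $\MO_S(L)\simeq\MO_S(M)\simeq\MO_S(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mu:\widetilde S\to S$ be the minimal resolution. We use the same letters for the pullbacks of $L$ and $M$. Then $K_{\widetilde S}+\widetilde C\sim-(L+M)$ for an effective divisor $\widetilde C$ with $\mu_*\widetilde C=C$. Both $L$ and $M$ have degree at least one on each curve not contracted by $\mu$, and in particular on each $(-1)$-curve.

Assume $\widetilde S\not\simeq\P^2$. As $-K_{\widetilde S}$ is big, $\widetilde S$ has a fibration over a smooth curve, say of genus $q$, with general fibre $\Phi\simeq\P^1$. From $(L+M+\widetilde C)\cdot\Phi=2$, we get $L\cdot\Phi=M\cdot\Phi=1$ and $\widetilde C\cdot\Phi=0$. Since $K_{\widetilde S}\cdot\Phi=-2$, a reducible fibre would contain at least two $(-1)$-curves, counted with multiplicity. This is impossible by $L\cdot\Phi=1$. Hence $\widetilde S$ is a $\P^1$-bundle and $\widetilde C\equiv c\Phi$ for some $c\geq0$. By
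\[
0<(L+M)^2=8(1-q)-4c,
\]
we have $q=0$. Let $\sigma$ be a section with $\sigma^2=-m\leq0$. Then
\[
2-m=-K_{\widetilde S}\cdot\sigma=(L+M)\cdot\sigma+c.
\]
Hence $m\leq2$. If $m\leq1$, then $\sigma$ is not contracted, which forces $m=c=0$ and $L\cdot\sigma=M\cdot\sigma=1$. If $m=2$, then $c=L\cdot\sigma=M\cdot\sigma=0$. In both cases, (2) holds.
\end{proof}

The use of duality in the next lemma follows Reid \cite{Rei94}.

\begin{lem}\label{l-nonnormal}
Let $T$ be a non-normal Gorenstein surface over a field such that $\omega_T^{-1}\simeq L\otimes M$ for ample invertible sheaves $L$ and $M$. Let $\nu:P\to T$ be the normalisation. Let $\ell\subset P$ and $\Gamma\subset T$ be the closed subschemes defined by the conductor ideal $\mathfrak c$. Set $k':=H^0(P,\MO_P)$. Then the following hold.
\begin{enumerate}
\item $P\simeq\P^2_{k'}$, $\ell$ is a line, and $\nu^*L\simeq\nu^*M\simeq\MO(1)$.
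\item $\Gamma$ is a regular curve, and $\ell\to\Gamma$ has degree two.
\end{enumerate}
\end{lem}

\begin{proof}
Let us show (1). By duality, we have
\[
\mathfrak c=\mathcal Hom(\nu_*\MO_P,\MO_T)\simeq\nu_*\omega_P\otimes\omega_T^{-1}.
\]
Hence $\ell$ is a nonzero effective Weil divisor with $K_P+\ell\sim\nu^*K_T$. Take $g:S\to P$ and $C$ as in Theorem \ref{t-bc}, applied over $k'$. Since $C+g^*\ell\neq0$, Lemma \ref{l-closed} gives $S\simeq\P^2$. Comparing degrees, we see that $C=0$ and that the pullbacks of $\ell$, $L$ and $M$ have degree one. Thus $P$ is geometrically normal, and $|\nu^*L|$ defines an isomorphism $P\simeq\P^2_{k'}$.

Let us show (2). By $\MO_\Gamma\subset\nu_*\MO_\ell$, the scheme $\Gamma$ is a curve. As $\nu_*\MO_P$ is Cohen--Macaulay and $T$ is Gorenstein, we have $\mathcal Hom(\mathfrak c,\MO_T)=\nu_*\MO_P$. Dualising $0\to\mathfrak c\to\MO_T\to\MO_\Gamma\to0$, we obtain
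\[
\nu_*\MO_\ell/\MO_\Gamma\simeq\nu_*\MO_P/\MO_T\simeq\mathcal Ext^1(\MO_\Gamma,\MO_T)\simeq\omega_\Gamma\otimes\omega_T^{-1}.
\]
This is a torsion-free sheaf of rank one on $\Gamma$. The rank shows that $\ell\to\Gamma$ has degree two. The normalisation of $\MO_\Gamma$ is contained in $\nu_*\MO_\ell$ and is torsion modulo $\MO_\Gamma$. Hence it equals $\MO_\Gamma$.
\end{proof}

\subsection{Normal surfaces}

\begin{thm}\label{t-surface}
Let $E$ be a normal surface over a field $k=H^0(E,\MO_E)$. Assume that $\omega_E^{-1}\simeq L\otimes M$ for ample invertible sheaves $L$ and $M$. Then one of the following holds.
\begin{enumerate}
\item $E\simeq\P^2_k$.
\item $E$ is a quadric in $\P^3_k$, and $L\simeq M\simeq\MO(1)$.
\item $\operatorname{char}k=2$, $E\simeq\Sigma_{K/k}$ for some $K$, and $L\simeq M\simeq\MO(1)$.
\end{enumerate}
\end{thm}

\begin{proof}
If $E$ is geometrically normal, then we apply Lemma \ref{l-closed} to $E\times_k\overline k$. Since $L$ and $M$ are defined over $k$, we get (1) or (2).

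In what follows, $E$ is not geometrically normal. Then $k$ has characteristic $p>0$, and $E$ becomes non-normal over a finite purely inseparable extension. Factor this extension into steps of degree $p$. We find fields $k\subset k_1\subset k_2$ with $[k_2:k_1]=p$ such that $T:=E\times_kk_1$ is normal and $T':=E\times_kk_2$ is not. As $k_1$ is algebraically closed in the function field of $T$, the scheme $T'$ is integral. By Lemma \ref{l-nonnormal}, its normalisation is $P=\P^2_{k'}$ for some field $k'$. The induced morphism
\[
\pi:P\to T
\]
is finite and purely inseparable of degree $p$. Hence the double cover $\ell\to\Gamma$ of Lemma \ref{l-nonnormal}(2) is purely inseparable, and so $p=2$.

We use the letters $L$ and $M$ also for their pullbacks to $T$. We have $\pi^*L\simeq\pi^*M\simeq\MO(1)$, and hence $L\equiv M$. Let $d$ be the self-intersection number of $L$ and set $\chi:=\chi(E,\MO_E)$. These numbers are the same for $E$ over $k$ and for $T$ over $k_1$. Note that $[k':k_1]=2d$.

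\begin{step}\label{s1}
We have $H^1(E,\MO_E)=0$ and $L\simeq M$. Moreover, one of the following holds.
\begin{enumerate}
\item[(a)] $d=2$.
\item[(b)] $d=4$, $h^1(E,L^{-1})=1$, and there is a non-split exact sequence
\begin{equation}\label{e-ext}
0\to\MO_T\to\pi_*\MO_P\to L\to0.
\end{equation}
\end{enumerate}
\end{step}

\begin{proof}[Proof of Step \ref{s1}]
By Serre duality and $L\equiv M$, the polynomial $\chi(L^j)$ is invariant under $j\mapsto-2-j$. Hence
\begin{equation}\label{e-RR}
\chi(L^j)=\chi+\frac d2\,j(j+2).
\end{equation}
Serre duality also gives $H^2(\MO_E)=H^2(L^{-1})=0$. Therefore
\[
\chi\leq1\qquad\text{and}\qquad h^1(L^{-1})=\frac d2-\chi.
\]
If $h^1(L^{-1})=0$, then we get $\chi=1$ and $d=2$.

Assume $h^1(L^{-1})\neq0$. Set $\mathcal Q:=\pi_*\MO_P/\MO_T$, which is torsion-free of rank one because $T$ is normal. As $H^0(P,\MO(-1))=H^1(P,\MO(-1))=0$, we have
\[
H^0(T,\mathcal Q\otimes L^{-1})\simeq H^1(T,L^{-1})\neq0.
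\]
Thus there is an injection $\iota:L\to\mathcal Q$. By (\ref{e-RR}), the Hilbert polynomial of its cokernel is
\[
d(j+1)(j+2)-\chi(L^j)-\chi(L^{j+1})=\frac d2-2\chi.
\]
It is constant, so $\iota$ is an isomorphism outside finitely many points. Since $T$ is normal and $\mathcal Q$ is torsion-free, $\iota$ is an isomorphism. Hence $d=4\chi$, which implies $\chi=1$, $d=4$ and $h^1(L^{-1})=1$. The resulting sequence (\ref{e-ext}) does not split, because $H^0(P,\MO(-1))=0$.

In both cases $\chi=1$, and hence $H^1(E,\MO_E)=0$. The numerically trivial invertible sheaf $L\otimes M^{-1}$ has Euler characteristic $1$, and $h^2(L\otimes M^{-1})=h^0(L^{-2})=0$. It therefore has a nonzero section and is trivial.
\end{proof}

\begin{step}\label{s2}
If {\rm (a)} holds, then {\rm (2)} holds.
\end{step}

\begin{proof}[Proof of Step \ref{s2}]
By (\ref{e-RR}) and $H^2(L)=0$, we have $h^0(L)\geq\chi(L)=4$. Take $C\in|L|$. From $H^1(\MO_E)=H^2(L^{-1})=0$, we get $H^1(C,\MO_C)=0$. Thus $L|_C$ is globally generated (Theorem \ref{t-Lipman}). Its sections lift to $E$ by $H^1(\MO_E)=0$, so $L$ is globally generated. The same two vanishings say that $L$ is $0$-regular with respect to $L$ in the sense of Castelnuovo--Mumford. Hence $h^0(L)=4$, and $\bigoplus_jH^0(E,L^j)$ is generated in degree one. Therefore $|L|$ embeds $E$ into $\P^3_k$ as a surface of degree two.
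\end{proof}

\begin{step}\label{s3}
If {\rm (b)} holds, then $\pi$ descends to a morphism $\pi_0:\P^2_K\to E$, where $[K:k]=8$ and $K^2\subset k$. Moreover, $\pi_0^*L\simeq\MO(1)$ and $(\pi_0)_*\MO_{\P^2_K}/\MO_E\simeq L$.
\end{step}

\begin{proof}[Proof of Step \ref{s3}]
Take a non-split extension
\[
0\to\MO_E\to\mathcal V\to L\to0.
\]
As $h^1(L^{-1})=1$, the pullback of $\mathcal V$ to $T$ is isomorphic to $\pi_*\MO_P$, compatibly with the inclusions of $\MO_T$.

Let $\mathrm{Fr}$ denote the absolute Frobenius morphism. We have $H^1(E,L^{-2})\simeq H^1(E,\MO_E)^\vee=0$. Hence $\MO_E\to\mathrm{Fr}^*\mathcal V$ has a retraction $\tau$. It makes $\mathcal V$ an $\MO_E$-algebra: for a local basis $1,z$, we set $z^2:=\tau(\mathrm{Fr}^*z)$. This rule does not depend on $z$, since the characteristic is two.

The algebra structure of $\pi_*\MO_P$ comes in the same way from the retraction $\mathrm{Fr}^*\pi_*\MO_P\to\MO_T$ given by squaring. A retraction is unique by $H^0(T,L^{-2})=0$. Therefore $P_0:=\Spec_E\mathcal V$ satisfies $P_0\times_kk_1\simeq P$ over $T$.

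Set $K:=H^0(P_0,\MO_{P_0})$. Then $K\otimes_kk_1=k'$, so $K$ is a field of degree $2d=8$ over $k$. We have $K^2\subset k$, as squares of sections of $\mathcal V$ lie in $\MO_E$. Finally, $P_0\times_Kk'\simeq\P^2_{k'}$ and $L$ pulls back to $\MO(1)$. Hence $P_0\simeq\P^2_K$.
\end{proof}

\begin{step}\label{s4}
If {\rm (b)} holds, then {\rm (3)} holds.
\end{step}

\begin{proof}[Proof of Step \ref{s4}]
By Step \ref{s3}, $S:=\bigoplus_{j\geq0}H^0(E,\mathcal V\otimes L^j)$ is a polynomial ring in three variables over $K$. The composition
\[
\mathcal V\to L\hookrightarrow\mathcal V\otimes L
\]
is an $\MO_E$-linear derivation, since it is locally $\partial/\partial z$. It induces a $k$-derivation $D:S\to S$ of degree one such that
\[
D^2=0\qquad\text{and}\qquad\Ker D=\bigoplus_{j\geq0}H^0(E,L^j).
\]

Choose $\alpha_0,\dots,\alpha_{r-1}\in K$ such that the elements $y_i:=D(\alpha_i)$ form a $K$-basis of the $K$-linear span of $D(K)\subset S_1$. Then $D(y_i)=0$. For $c\in K$, write
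\[
D(c)=\sum_i\partial_i(c)\,y_i.
\]
The maps $\partial_i$ are $k$-derivations of $K$ with $\partial_i(\alpha_j)=\delta_{ij}$, and their common kernel is $H^0(E,\MO_E)=k$. The equation
\[
0=D^2(c)=\sum_{i,j}\partial_j\partial_i(c)\,y_iy_j
\]
shows that $\partial_i^2=0$ and $\partial_i\partial_j=\partial_j\partial_i$. Thus the $\partial_i$ span a restricted Lie algebra of derivations of dimension $r$ over $K$. By the Jacobson correspondence, $[K:k]=2^r$, and hence $r=3$.

It follows that $S=K[y_0,y_1,y_2]$, $K=k(\alpha_0,\alpha_1,\alpha_2)$ and $\partial_i=\partial/\partial\alpha_i$. So $(S,D)$ is the pair of Definition \ref{d-Sigma}, and $(E,L)\simeq(\Sigma_{K/k},\MO(1))$.
\end{proof}

The theorem follows from Steps \ref{s1}, \ref{s2} and \ref{s4}.
\end{proof}

\section{Contractions of threefolds}

\subsection{Two-dimensional fibres}

\begin{lem}\label{l-divisor}
We use Notation \ref{n-local}. Assume that $f$ is extremal, $n=3$, $\dim A\geq2$, and $\dim F=2$. Then $E:=F_{\red}$ is a prime divisor, $-E$ is $f$-ample, $f$ is birational, and $\Ex(f)=E$.
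\end{lem}

\begin{proof}
Let $E_1,\dots,E_s$ be the two-dimensional components of $F_{\red}$. They are prime divisors on $X$. Take $0\neq t\in\m$ and write
\[
\operatorname{div}_X(t)=\sum_ib_iE_i+G,
\]
where $b_i>0$ and $G$ is an effective divisor containing no $E_i$. We have $G\neq0$ by $\dim A\geq2$.

Pick a curve $C\subset E_1$ not contained in $G$. Then $G\cdot C\geq0$, and so $E_i\cdot C\leq0$ for some $i$. As $f$ is extremal, $-E_i$ is $f$-nef. Hence every curve in $F$ which meets $E_i$ is contained in $E_i$. Since $F$ is connected, we get $E=E_i$.

The divisor $G$ meets $F$, because $f$ is proper. Thus $G|_E$ is a nonzero effective Cartier divisor, and it has positive degree on some curve. By extremality, $G$ is $f$-ample, and hence so is $-E$. Therefore every curve in a fibre of $f$ lies in $E$. This implies the last two assertions.
\end{proof}

\begin{prop}\label{p-normal}
In the situation of Lemma \ref{l-divisor}, $E$ is normal.
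\end{prop}

\begin{proof}
The sheaves $L:=\MO_E(-K_X)$ and $M:=\MO_E(-E)$ are ample, and $E$ is a Gorenstein surface over $\kappa$ with $\omega_E^{-1}\simeq L\otimes M$. Suppose that $E$ is not normal. We apply Lemma \ref{l-nonnormal} to $T=E$ and use its notation.

Let $I\subset\MO_X$ be the ideal sheaf of $\Gamma$. As $\Gamma$ and $X$ are regular, $I/I^2$ is locally free of rank two on $\Gamma$. We have $\mathfrak c=\nu_*\MO_P(-\ell)$ and $\mathfrak c^2=\nu_*\MO_P(-2\ell)$. Hence there is a surjection
\[
I/I^2\to\mathfrak c/\mathfrak c^2\simeq\nu_*\MO_\ell(-1).
\]
Its target has rank two, since $\ell\to\Gamma$ has degree two. So it is an isomorphism, and $\chi(I/I^2)=\chi(\MO_\ell(-1))=0$. The Riemann--Roch theorem on $\Gamma$ gives
\[
\deg(I/I^2)=-2\chi(\MO_\Gamma)=\deg\omega_\Gamma.
\]
On the other hand, adjunction for $\Gamma\subset X$ gives
\[
\deg\omega_\Gamma=-\deg(L|_\Gamma)-\deg(I/I^2).
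\]
Therefore $\omega_\Gamma^2\otimes L|_\Gamma$ has degree zero, and so does its pullback to $\ell\simeq\P^1_{k'}$. However, $L$ pulls back to $\MO_\ell(1)$, so this pullback is $\MO_\ell(m)$ for an odd integer $m$. This is a contradiction.
\end{proof}

\begin{prop}\label{p-point}
In the situation of Lemma \ref{l-divisor}, the following hold.
\begin{enumerate}
\item $H^0(E,\MO_E)=\kappa$, $f$ is the blowup along $\m$, and
\[
\gr_\m A\simeq\bigoplus_{j\geq0}H^0(E,\MO_E(-jE)).
\]
\item One row of the table in Theorem \ref{intro-main} applies.
\item In the cases {\rm (E2)--(E5)}, $A$ is Cohen--Macaulay.
\item In the case {\rm (E6)}, $K_Y$ is Cartier, $K_X=f^*K_Y+E$, and $H^2_\m(A)\simeq\kappa$. In particular, $A$ is terminal and not Cohen--Macaulay.
\end{enumerate}
\end{prop}

\begin{proof}
Set $k:=H^0(E,\MO_E)$ and $M:=\MO_E(-E)$. By Proposition \ref{p-normal} and Theorem \ref{t-surface}, the pair $(E,M)$ is one of
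\[
(\P^2_k,\MO(1)),\quad(\text{a normal quadric},\MO(1)),\quad(\P^2_k,\MO(2)),\quad(\Sigma_{K/k},\MO(1)).
\]
In each case, $\bigoplus_jH^0(E,M^j)$ is generated in degree one over $k$, and $H^i(E,M^j)=0$ for $i>0$ and $j\geq0$. For the last pair, this follows from Proposition \ref{p-Sigma}. Consider the exact sequences
\[
0\to\MO_X(-(j+1)E)\to\MO_X(-jE)\to M^j\to0.
\]
By Serre vanishing and descending induction on $j$, we obtain
\begin{equation}\label{e-van}
H^i(X,\MO_X(-jE))=0\qquad(i>0,\ j\geq0).
\end{equation}
Thus Lemma \ref{l-gr} applies to $I=\MO_X(-E)$. It gives $k=\kappa$ and the description of $\gr_\m A$. As $-E$ is $f$-ample, it also gives
\[
X=\Proj\bigoplus_{j\geq0}H^0(X,\MO_X(-jE))=\Proj\bigoplus_{j\geq0}\m^j.
\]
Thus (1) holds. By (1), $\mult A$ is the degree of $(E,M)$ and $\dim_\kappa\m/\m^2=h^0(E,M)$, which proves (2). For the first three pairs, $\gr_\m A$ is Cohen--Macaulay, which proves (3).

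Let us show (4). The invertible sheaf $N:=\omega_X(-E)$ satisfies $N|_E\simeq\omega_E\otimes M^2\simeq\MO_E$. The proof of (\ref{e-van}) shows that $H^1(X,N(-E))=0$. Hence a trivialisation of $N|_E$ lifts to $X$, and $\omega_X\simeq\MO_X(E)$. Therefore $K_Y$ is Cartier and $K_X=f^*K_Y+E$. By (\ref{e-van}) and Proposition \ref{p-Sigma}(2), we get
\[
H^1(X,\omega_X)\simeq H^1(X,\MO_X(E))\simeq H^1(E,M^{-1})\simeq\kappa.
\]
Since $Rf_*\MO_X=\MO_Y$ by (\ref{e-van}), Grothendieck duality identifies $R\Gamma(X,\omega_X)[3]$ with the normalised dualising complex of $A$. By local duality, $H^2_\m(A)$ is the Matlis dual of $H^1(X,\omega_X)$. Thus (4) holds.
\end{proof}

\subsection{Classification}

\begin{thm}\label{t-main}
Let $f:X\to Y$ be an extremal Mori contraction with $\dim X=3$ and $\dim Y\geq2$. Then $f$ is a conic bundle over a regular scheme, or $f$ is a blowup of one of the types {\rm (E1)--(E6)} described in Theorem \ref{intro-main}.
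\end{thm}

\begin{proof}
Assume first that every fibre has dimension at most one. If $\dim Y=2$, then we apply Theorem \ref{t-conic}. If $\dim Y=3$, then we apply Theorem \ref{t-blowup}. The centre is connected because $f$ is extremal, so $f$ is of type (E1).

Assume next that the fibre over some $y\in Y$ has dimension two. The generic fibre has dimension at most one. Hence $\dim\MO_{Y,y}\geq2$ by (\ref{e-dim}), and Lemma \ref{l-divisor} applies over $A:=\MO_{Y,y}$. Thus $f$ is birational and $\dim A=3$. In particular, $y$ is a closed point, and the reduced fibre $E$ over $y$ is a prime divisor on $X$. As $f$ is extremal, $-E$ is ample over the whole of $Y$, which implies $\Ex(f)=E$. The remaining assertions follow from Proposition \ref{p-point}.
\end{proof}

\subsection{Examples}

We now construct contractions of type (E6). Fix $K/\kappa$ as in Definition \ref{d-Sigma}, with $k=\kappa$, and set $\Sigma:=\Sigma_{K/\kappa}$. The first example is a cone over a Fano variety violating Kodaira vanishing. Such cones were used by Totaro \cite{Tot19} to construct terminal singularities which are not Cohen--Macaulay.

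\begin{ex}[Equal characteristic]\label{e-equal}
Consider
\[
f:X:=\Spec_\Sigma\bigoplus_{j\geq0}\MO(j)\to Y:=\Spec R.
\]
By Proposition \ref{p-Sigma}, $X$ is a regular threefold over $\kappa$, $f_*\MO_X=\MO_Y$, and $f$ is the blowup of the vertex. The exceptional divisor $E\simeq\Sigma$ satisfies $\MO_E(-E)\simeq\MO(1)$. By adjunction, $\MO_E(-K_X)\simeq\MO(1)$. As $\Sigma$ is finitely covered by a plane, its Picard number is one. Hence $f$ is an extremal Mori contraction of type (E6).
\end{ex}

\begin{ex}[Mixed characteristic]\label{e-mixed}
Let $\Lambda$ be a Cohen ring of $\kappa$, and denote lifts of the $a_i$ to $\Lambda$ by the same letters. Then
\[
Q:=\Lambda[[y_0,y_1,y_2]]/(2-y_0^2)
\]
is a regular local ring of mixed characteristic with regular parameters $y_0,y_1,y_2$. Let $V\to\Spec Q$ be the blowup of the closed point. It has exceptional divisor $\P^2_\kappa$ and standard charts $V_0,V_1,V_2$. Let $X$ be the normalisation of $V$ in the \'etale algebra
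\[
(\Frac Q)[U_1,U_2]/(U_1^2-a_1y_0^2-a_0y_1^2,\ U_2^2-a_2y_0^2-a_0y_2^2),
\]
and let $E\subset X$ be the scheme-theoretic inverse image of $\P^2_\kappa$.

Let us show that $E\simeq\Sigma$ over $\P^2_\kappa$. Set $s_i:=y_i/y_0$ and $v_i:=U_i/y_0$. The ring
\[
\MO(V_0)[v_1,v_2]/(v_1^2-a_1-a_0s_1^2,\ v_2^2-a_2-a_0s_2^2)
\]
reduces modulo $y_0$ to the regular ring of Proposition \ref{p-Sigma}(3). Hence it is regular along $\{y_0=0\}$, and its spectrum coincides with $X$ there. So $E$ and $\Sigma$ are isomorphic over $V_0\cap\P^2_\kappa$. Being a Cartier divisor on a normal scheme, $E$ has no embedded points, and all its components dominate $\P^2_\kappa$. Thus $E$ is integral and $\Sigma$ is its normalisation.

Set $U_3:=(y_1U_2-y_2U_1)/y_0$. Using $2=y_0^2$, we compute
\[
U_3^2=a_2y_1^2+a_1y_2^2+y_1y_2(a_0y_1y_2-U_1U_2).
\]
Therefore $U_1/y_j$, $U_2/y_j$ and $U_3/y_j$ are integral over $\MO(V_j)$ for each $j$. They are thus regular functions on the inverse image of $V_j$ in $X$. By the relation $y_0u_{12}=y_1u_{02}+y_2u_{01}$ in $R$, their restrictions to $E$ are $u_{01}/y_j$, $u_{02}/y_j$ and $u_{12}/y_j$. These generate the coordinate ring of the $j$-th chart of $\Sigma$ over that of $\P^2_\kappa$ (Proposition \ref{p-Sigma}(3)). Hence $E=\Sigma$.

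Every closed point of $X$ lies on the regular connected Cartier divisor $E$. So $X$ is regular and integral. The ring $A:=H^0(X,\MO_X)$ is a normal local domain finite over $Q$. The morphism $f:X\to\Spec A$ is projective and birational, with $\Ex(f)=E$ and $\MO_E(-E)\simeq\MO(1)$. As in Example \ref{e-equal}, $f$ is an extremal Mori contraction of type (E6).
\end{ex}

\begin{thm}\label{t-exist}
A contraction of type {\rm (E6)} with residue field $\kappa$ exists if and only if $\operatorname{char}\kappa=2$ and $[\kappa:\kappa^2]\geq8$. In this case, every $\Sigma_{K/\kappa}$ is the exceptional divisor of such a contraction, both in equal and in mixed characteristic.
\end{thm}

\begin{proof}
An extension $K/\kappa$ as in Definition \ref{d-Sigma} exists if and only if $\operatorname{char}\kappa=2$ and $[\kappa^{1/2}:\kappa]\geq8$. The assertion follows from Examples \ref{e-equal} and \ref{e-mixed}.
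\end{proof}

\begin{cor}\label{c-smooth}
Let $f:X\to Y$ be a birational extremal Mori contraction of varieties over a perfect field $k$, so that $X$ is smooth. If $\operatorname{char}k\neq2$ or $\dim X\leq5$, then $Y$ is Cohen--Macaulay at every point of codimension at most three. This fails for some $f$ with $\dim X=6$ whenever $\operatorname{char}k=2$.
\end{cor}

\begin{proof}
Since $Y$ is normal, it is enough to consider a point $y\in Y$ of codimension three over which $f$ is not an isomorphism. If $\operatorname{char}k=2$, then $[\kappa(y):\kappa(y)^2]=2^{\dim X-3}$. Under our assumption, the localisation of $f$ at $y$ is therefore not of type (E6). The first assertion follows from Theorem \ref{t-main} and Proposition \ref{p-point}(3).

For the second one, carry out Definition \ref{d-Sigma} and Example \ref{e-equal} with the polynomial rings $k[a_0,a_1,a_2]\subset k[\alpha_0,\alpha_1,\alpha_2]$ in place of the two fields. The chart in Proposition \ref{p-Sigma}(3) becomes the affine space with coordinates $a_0,s_1,s_2,v_1,v_2$. Hence $X$ is a smooth sixfold, and $f$ contracts a divisor $E$ onto $\A^3_k$. Over the generic point of $\A^3_k$, we recover Example \ref{e-equal} for $\kappa=k(a_0,a_1,a_2)$. The divisor $E$ is finitely covered by $\P^2_k\times_k\A^3_k$, whose Picard group is $\Z$. Therefore $f$ is an extremal Mori contraction, and it has type (E6) at the generic point of $f(E)$.
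\end{proof}

\end{document}
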